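\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem*{summary}{Summary of Main Result}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
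\newcommand{\re}{\operatorname{Re}}

\title[Final states for the Alber equation]{Quasi-periodic final states for the Alber equation with periodic data of any size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Alber equation, the one-dimensional cubic Schr\"odinger equation for density matrices, which models random water waves as well as infinite quantum gases. For smooth, spatially periodic data with exponentially decaying correlations, of any size and for either sign of the interaction, we prove convergence to a solution which is quasi-periodic in time. We also determine exactly when the final state is homogeneous, and we show that the modulational instability leads to perpetual recurrence.
\end{abstract}

\maketitle

\section{Introduction}

Mean-field equations can relax even though they are reversible, because oscillations move to finer and finer scales in velocity. Close to a stable homogeneous state this is Landau damping, which is now a theorem for the periodic Vlasov--Poisson system \cite{MV}. Much less is known about large data, or about what remains once an instability has developed. A long-standing expectation in plasma physics is that the field settles into a superposition of undamped waves, see \cite{BGK,LD}.

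We take up this final state problem for the Alber equation \cite{Al}, given in \eqref{alber} below. For this equation two different answers have been proposed, already for small modulations of an unstable homogeneous state. A formal expansion led Janssen \cite{Ja} to predict that phase mixing drives the amplitude of the modulation to a limit. The computations of Stiassnie--Regev--Agnon \cite{SRA} show instead a recurrence of Fermi--Pasta--Ulam type.

Our main result, Theorem \ref{main}, describes the long-time behavior of periodic solutions with no assumption of smallness, stability or genericity. Theorem \ref{thm:rec} then shows that, for a nondegenerate unstable state and a sufficiently small generic modulation, it is the recurrence which occurs, and that it never ends.

\medskip
The unknown is a non-negative operator $\gamma(t)$ on $L^2(\R)$, identified with its kernel $\gamma(t,x,y)$. With $p=-i\partial_x$, the equation reads
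\begin{equation}\label{alber}
i\partial_t\gamma=[h,\gamma],\qquad h=p^2+2\kappa\rho_\gamma,\qquad \rho_\gamma(x)=\gamma(x,x).
\end{equation}
The interaction is repulsive for $\kappa=1$ and attractive, as for water waves, for $\kappa=-1$. We call a kernel \emph{periodic} if
\[
\gamma(x+2\pi,y+2\pi)=\gamma(x,y);
\]
other periods are obtained by scaling. The Wigner transform of such a kernel lives on $\T\times\R$, where $\T=\R/2\pi\Z$. Thus nothing can disperse in space, while the velocities form a continuum, as in \cite{MV}. The Fourier multipliers $f(p)$ are stationary solutions, which we call \emph{homogeneous}.

Our setting is related to that of Mendelson--Nahmod--Pavlovi\'c--Staffilani \cite{MNPS}. They construct conserved quantities for the cubic Gross--Pitaevskii (GP) hierarchy by running the Riccati recursion of the cubic NLS on density matrices, with products replaced by collision operators. If $\gamma$ solves \eqref{alber}, then $(\gamma^{\otimes k})_k$ solves that hierarchy, although it has neither Bose symmetry nor finite trace. The recursion is local, apart from partial traces which only discard spectator particles. Omitting these traces, we obtain
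\begin{equation}\label{rec}
\Gamma_1=\gamma,\qquad \Gamma_{n+1}=-i\partial_x\Gamma_n+\kappa\sum_{k=1}^{n-1}\rho_{\Gamma_{n-k}}(x)\,\Gamma_k,\qquad I_n=\frac1{2\pi}\int_\T\rho_{\Gamma_n}\,dx .
\end{equation}
Our proofs use a Lax operator $L$, formally related to \eqref{rec}, and the generating function of the $I_n$ continues to a conserved Riemann surface with boundary. The maximum principle on this surface bounds the Bloch eigenfunctions of $L$ uniformly in time. Distinct eigenfunctions travel with distinct velocities, and as a result they become orthogonal in the limit. We then show that a limiting state is determined by finitely many angles.

\medskip
Leaving the precise hypotheses to \S\ref{sec:main}, we can describe the outcome as follows.

\begin{summary}
Let $\gamma(0)\geq0$ be smooth and periodic, with exponential decay in $|x-y|$. There is a solution $\gamma^+$ of \eqref{alber}, quasi-periodic in time with finitely many frequencies, such that for every $r>0$
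\[
\sup_{|x-y|\leq r}|\gamma(t,x,y)-\gamma^+(t,x,y)|\longrightarrow0\qquad\text{as } t\to+\infty .
\]
The state $\gamma^+$ is homogeneous if and only if a certain eigenvalue of $L$ at time zero, as a function of the quasi-momentum, continues holomorphically to the upper half-plane.
\end{summary}

\begin{rmk}
Exponential decay in $x-y$ means that the Wigner transform is analytic in velocity. The conclusion gives uniform convergence of the density and weak convergence of the Wigner transform, which are the usual modes of convergence in Landau damping. We do not obtain a rate, and our method is tied to the contact interaction in one dimension.
\end{rmk}

\subsection*{Organization of paper}
Earlier work and the construction of global solutions are the subject of \S\ref{sec:alber}. In \S\ref{sec:lax} we introduce the Lax operator and its spectrum, which allows us to state the results in \S\ref{sec:main}. We study the eigenfunctions for large times in \S\ref{sec:bloch}. The main theorem and its two applications are proved in \S\ref{sec:final}.

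\section{On the Alber equation}\label{sec:alber}

\subsection{History of the long-time problem}

Alber \cite{Al} derived \eqref{alber} for the correlation function of a random sea, together with a criterion for linear instability. Athanassoulis--Athanassoulis--Ptashnyk--Sapsis \cite{AAPS} proved local well-posedness and linear Landau damping for localized perturbations. Athanassoulis \cite{At} recently obtained global solutions, and a nonlinear stability estimate near stable states, for trace class operators on $L^2(\T)$, where the velocities are discrete. To our knowledge the unstable regime has been studied only formally or numerically \cite{Ja,SRA,AKK}.

In quantum mechanics, \eqref{alber} is the Hartree equation at positive density. Its long-time analysis was begun by Lewin--Sabin \cite{LS} and continued, among other works, in \cite{CHP,CdS,BHS,NY}. These papers treat small localized perturbations of stable states in dimension at least two.

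Several of our tools have classical origins. The integrability of the NLS with infinitely many components was used by Zakharov \cite{Za}, and for finite rank our $L$ is a form of the constrained KP Lax operator, see \cite{KSS}. Lemma \ref{lem:lax} is a version of the factorization formula of Symes \cite{Sy}. Spectral curves and quasi-periodic solutions for time-dependent Schr\"odinger equations were developed in \cite{Kr,DKMM}, and the opening of double points explains recurrence for the scalar NLS \cite{GS}. The ordering by velocities in \S\ref{sec:sep} is analogous to the sorting property of the Toda flow \cite{Mo}, and periods of harmonic functions play the same role for us as in Widom's theory of orthogonal polynomials \cite{Wi}. Finally, relaxation to finitely many frequencies was predicted on physical grounds for the integrable BCS model in \cite{YTA}. We know of no earlier theorem describing the final states of large periodic solutions of \eqref{alber}.

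\subsection{Global solutions}

\begin{defn}
Let $\cS$ be the space of smooth periodic kernels all of whose derivatives decay faster than any power of $|x-y|$. Let $\cD$ be the set of non-negative $\gamma_0\in\cS$ such that, for some $\delta>0$ and all $\alpha$,
\[
|\partial^\alpha\gamma_0(x,y)|\leq C_\alpha e^{-\delta|x-y|}.
\]
Given $C_0$, let $\cX$ be the set of positive semidefinite periodic kernels with
\[
|\gamma(x,y)|\leq C_0,\qquad |\gamma(x,y)-\gamma(x',y)|\leq C_0|x-x'|^{1/2}.
\]
With locally uniform convergence, $\cX$ is a compact metric space.
\end{defn}

\begin{prop}\label{prop:gwp}
For $\gamma_0\in\cD$, equation \eqref{alber} has a unique solution $\gamma\in C^\infty(\R;\cS)$ with $\gamma(0)=\gamma_0$. The mean $\bar\rho$ of $\rho=\rho_\gamma$ is conserved, and $\gamma(t)\in\cX$ for all $t$, with $C_0$ depending only on a bound for $\|\gamma_0\|_{C^2}$.
\end{prop}

\begin{proof}
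Since $\gamma_0$ is positive semidefinite, $\gamma_0(x,y)=\langle u_0(y),u_0(x)\rangle$ for a smooth function $u_0$ whose values span a Hilbert space $\cK$. By periodicity, $u_0(x+2\pi)=\tau u_0(x)$ for a unitary $\tau$. With this boundary condition, consider
\begin{equation}\label{vnls}
i\partial_tu=-\partial_x^2u+2\kappa|u|^2u .
\end{equation}
The usual contraction argument gives local well-posedness in $H^s((0,2\pi);\cK)$ for integers $s\geq1$. The mass $\int|u|^2$ and the energy $\int|u_x|^2+\kappa|u|^4$ are conserved; they are $2\pi I_1$ and $2\pi I_3$. Since $\|u\|_\infty^2\leq\|u\|_2^2+2\|u\|_2\|u_x\|_2$, they bound the $H^1$ norm for either sign of $\kappa$. Higher norms remain finite by Gronwall's inequality. Hence $\gamma(t,x,y)=\langle u(t,y),u(t,x)\rangle$ is a smooth global solution with values in $\cX$.

Now let $V(t,x)$ be smooth, real and periodic in $x$. The linear equation
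\begin{equation}\label{lin}
i\partial_t\gamma=\bigl(-\partial_x^2+\partial_y^2+V(t,x)-V(t,y)\bigr)\gamma
\end{equation}
is well-posed in $\cS$, by $L^2$ estimates over a period for the functions $(x-y)^j\partial^\alpha\gamma$ with $j+|\alpha|\leq s$. By duality its bounded periodic solutions are unique. Taking $V=2\kappa|u|^2$ gives $\gamma\in C^\infty(\R;\cS)$. Conversely, given any solution in this class, evolve $u_0$ linearly with the potential $V=2\kappa\rho$. Uniqueness for \eqref{lin} gives $\gamma=\langle u(y),u(x)\rangle$, so $u$ is the solution of \eqref{vnls}.
\end{proof}

Let $\hat\gamma(t,k,z)$ be the $k$-th Fourier coefficient of $x\mapsto\gamma(t,x+\frac z2,x-\frac z2)$. By \eqref{lin}, $|(\partial_t+2k\partial_z)\hat\gamma|\leq4C_0\|\rho(t)-\bar\rho\|_\infty$. Following a characteristic to $z=0$, we find
\begin{equation}\label{transport}
|\hat\gamma(t,k,z)|\leq C(1+|z|)\sup_{|t'-t|\leq|z|}\|\rho(t')-\bar\rho\|_\infty,\qquad k\neq0 .
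\end{equation}

\section{Definition of the Lax operator and of its spectral curve}\label{sec:lax}

We first define the Lax operator. We then collect some tools, and use them to describe the spectrum of this operator at time zero.

\subsection{The recursion and the Lax operator}

The computation in this paragraph is formal and relates the recursion to the Lax operator. For $\Gamma=\sum\Gamma_n\lambda^{-n}$, the recursion \eqref{rec} reads
\[
\lambda\Gamma=\gamma-i\partial_x\Gamma+\kappa\rho_\Gamma(x)\Gamma .
\]
Define $\ell(x)$ by $i\ell'/\ell=\lambda-\kappa\rho_\Gamma$. Then $\partial_x(\ell\Gamma)=-i\ell\gamma$. Integrating and restricting to the diagonal, we get
\[
i\ell'(y)-i\kappa\int_{-\infty}^y\ell(x)\gamma(x,y)\,dx=\lambda\ell(y),\qquad \ell(y+2\pi)=e^{-2\pi i\xi}\ell(y),
\]
where
\begin{equation}\label{gen}
\xi=\lambda-\kappa\sum_{n\geq1}I_n\lambda^{-n}.
\end{equation}
So the $I_n$ encode the relation between the eigenvalue $\lambda$ and the quasi-momentum $\xi$ for the operator
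\[
L_\gamma=p-i\kappa R_\gamma,\qquad R_\gamma\psi(x)=\int_x^\infty\gamma(x,y)\psi(y)\,dy .
\]

Let $\frh=L^2(\T)$, let $e_n$ be its Fourier basis and $P_n$ the orthogonal projection on $e_n$. We write $\C_+$ for the open upper half-plane. Applying $L_\gamma$ to $e^{i\xi x}\phi(x)$ gives the following operators.

\begin{defn}
For a bounded continuous periodic kernel $\gamma$ and $\xi\in\C_+$, we set
\[
R_\gamma(\xi)\phi(x)=\int_0^\infty\gamma(x,x+z)e^{i\xi z}\phi(x+z)\,dz,\qquad L_\gamma(\xi)=p+\xi-i\kappa R_\gamma(\xi),
\]
the latter with domain $H^1(\T)\subset\frh$. If $\gamma\in\cS$, real $\xi$ are allowed as well. A family of operators is \emph{covariant} if $Z(\xi+1)=e^{-ix}Z(\xi)e^{ix}$.
\end{defn}

Both families are covariant. For $\gamma\in\cX$ and $\xi\in\C_+$, the operator $R_\gamma(\xi)$ is Hilbert--Schmidt, satisfies $\|R_\gamma(\xi)\|\leq C_0/\im\xi$, and is norm continuous in $(\gamma,\xi)$. For $\gamma\in\cS$, differentiation and integration by parts give
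\begin{equation}\label{ibp}
pR_\gamma=i\rho_\gamma-iR_{\partial_x\gamma},\qquad R_\gamma p=i\rho_\gamma+iR_{\partial_y\gamma}.
\end{equation}

From now on $\gamma(t)$ is a solution with data in $\cD$, and $L(t,\xi)=L_{\gamma(t)}(\xi)$. For real $\xi$, let $U(t,\xi)$ be the unitary propagator on $\frh$ of $h(t,\xi)=(p+\xi)^2+2\kappa\rho(t)$. For complex $\xi$ the following lemma provides a substitute.

\begin{lem}\label{lem:lax}
There is a covariant family of invertible operators $S(t,\xi)$ such that
\[
L(t,\xi)=S(t,\xi)L(0,\xi)S(t,\xi)^{-1},\qquad\im\xi\geq0 .
\]
For each $t$, the functions $S(t,\cdot)^{\pm1}$ are bounded and continuous on $\overline{\C_+}$ and holomorphic in $\C_+$. If $\xi$ is real and $L(0,\xi)\phi=\lambda\phi$, then
\begin{equation}\label{SU}
U(t,\xi)\phi=e^{-it\lambda^2}S(t,\xi)\phi .
\end{equation}
\end{lem}

\begin{proof}
The kernel of $R=R_{\gamma(t)}$ is $\mathbf 1_{y>x}\gamma$. Applying $-(\partial_x+\partial_y)(\partial_x-\partial_y)$ to it gives $[p^2,R]=R_{[p^2,\gamma]}+2\rho'$. Thus $i\partial_tR=[h,R]-2\rho'$, and since $[h,p]=2i\kappa\rho'$,
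\begin{equation}\label{lax}
i\partial_tL=[h,L].
\end{equation}
By \eqref{ibp}, $L^2=h+M$ with $M=-\kappa R_{(\partial_x-\partial_y)\gamma}-R^2$. These identities hold on functions $e^{i\xi x}\phi$ with $\phi$ smooth and periodic and $\im\xi\geq0$. The operators $M(t,\xi)$ are bounded on each $H^s(\T)$, uniformly in $\xi$ and locally uniformly in $t$. They are continuous in $(t,\xi)$ and holomorphic in $\xi\in\C_+$.

Define $S$ by $i\partial_tS=-MS$ and $S(0)=1$. It inherits these properties, and $i\partial_t(S^{-1}LS)=S^{-1}[h+M,L]S=0$. Finally, $\phi$ is smooth, and $\phi(t)=e^{-it\lambda^2}S\phi$ satisfies $i\partial_t\phi(t)=(L^2-M)\phi(t)=h\phi(t)$.
\end{proof}

\subsection{Functional analytic tools}

We use analytic perturbation theory for isolated eigenvalues \cite{Ka} without comment, together with three classical facts.
\begin{itemize}
\item[(F1)] (Bari, see \cite[Ch.~VI]{GK}.) If $(\phi_n)\subset\frh$ has a biorthogonal sequence and $\sum\|\phi_n-e_n\|^2<\infty$, then $(\phi_n)$ is a Riesz basis.
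\item[(F2)] (Fatou, see \cite{RR}.) A bounded holomorphic function on a half-disc, with values in a separable Hilbert space, has nontangential limits in norm almost everywhere on the diameter. If a uniformly bounded sequence of such functions converges pointwise, the boundary values converge weak-$*$ to those of the limit.
\item[(F3)] (Smirnov, see \cite{RR}.) If $g$ is the quotient of a bounded holomorphic function on $\C_+$ by a bounded outer function, and $|g|\leq K$ almost everywhere on $\R$, then $|g|\leq K$ on $\C_+$.
\end{itemize}

\begin{lem}\label{lem:grass}
Let $T$ be a linear map of a finite-dimensional complex space, $\Lambda_0$ a subspace, and $\Lambda_t=e^{itT}\Lambda_0$. Suppose that $t_j,t_j'\to+\infty$ and that $e^{i(t_j-t_j')\re\nu}\to1$ for every eigenvalue $\nu$ of $T$. Then the distance from $\Lambda_{t_j}$ to $\Lambda_{t_j'}$ in the Grassmannian tends to zero. If distinct eigenvalues of $T$ have distinct imaginary parts, then $\Lambda_t$ converges as $t\to+\infty$.
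\end{lem}

\begin{proof}
Write $T=T_1+iT_2+T_3$ with commuting terms, where $T_1,T_2$ are diagonalizable with real spectrum and $T_3$ is nilpotent. The Pl\"ucker vector of $e^{t(-T_2+iT_3)}\Lambda_0$ is a finite sum of terms $t^ke^{t\sigma}v_{k,\sigma}$, with $\sigma$ real and $v_{k,\sigma}$ an eigenvector of the map induced by $T_2$. The dominant term shows that this subspace converges to a $T_2$-invariant subspace $\Lambda_\infty$. As $e^{itT_1}$ is a bounded group, $\Lambda_t$ is asymptotic to $e^{itT_1}\Lambda_\infty$, which gives the first claim. Under the last hypothesis $T_1$ is a polynomial in $T_2$, so it preserves $\Lambda_\infty$.
\end{proof}

The next lemma will be our way of proving that two states coincide. Put $H=\{\im\xi>8C_0\}$. For $\gamma,\gamma'\in\cX$, a \emph{$K$-conjugacy} is a covariant holomorphic family $Z(\xi)$, $\xi\in H$, with
\[
L_{\gamma'}(\xi)=Z(\xi)L_\gamma(\xi)Z(\xi)^{-1},\qquad\|Z(\xi)^{\pm1}\|\leq K .
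\]

\begin{lem}\label{lem:rigid}
Let $\gamma,\gamma'\in\cX$.
\begin{enumerate}
\item For $\xi\in H$, the spectrum of $L_\gamma(\xi)$ consists of one simple eigenvalue in each disc $|\lambda-\xi-n|<\frac14$, $n\in\Z$, and suitably normalized eigenvectors form a Riesz basis.
\item If there is a $1$-conjugacy between $\gamma$ and $\gamma'$, then $\gamma=\gamma'$.
\end{enumerate}
\end{lem}

\begin{proof}
The location of the spectrum follows from $\|R_\gamma(\xi)\|<\frac18$. By the resolvent identity, the Riesz projection for the $n$-th disc sends $e_n$ to $e_n+O(\|R_\gamma(\xi)e_n\|)$. Since $R_\gamma(\xi)$ is Hilbert--Schmidt, (F1) applies.

A $1$-conjugacy $Z$ is unitary. So $Z^*=Z^{-1}$ is both antiholomorphic and holomorphic, and $Z$ is constant. By covariance it commutes with $e^{ix}$, hence it is multiplication by a function $q$. It preserves $H^1$, so $q\in H^1$, and
\[
-iq'=i\kappa\bigl(R_{\gamma'}(\xi)q-qR_\gamma(\xi)\bigr).
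\]
The right side is compact and the left side is a multiplication operator, so $q'=0$. Therefore $R_\gamma(\xi)=R_{\gamma'}(\xi)$ on $H$. Applying this to the constant function and inverting the Laplace transform gives $\gamma=\gamma'$ for $y\geq x$. Both kernels are Hermitian, so they agree everywhere.
\end{proof}

\subsection{The spectral curve}

Let $\cB$ be the set of $\xi\in\overline{\C_+}$ for which $L(0,\xi)$ has an eigenvalue that is not algebraically simple. Let $D$ be $\C_+$ with the vertical slits $[\re b,b]$, $b\in\cB$, removed, and let $J=\R\setminus\re\cB$. All three sets are invariant under $\Z$.

\begin{prop}\label{prop:curve}
The set $\cB$ is finite modulo $\Z$. There is a holomorphic function $\lambda$ on $D$ such that the eigenvalues of $L(0,\xi)$, $\xi\in D$, are the distinct numbers
\[
\lambda_n(\xi)=\lambda(\xi+n),\qquad n\in\Z .
\]
The $\lambda_n$ and their Riesz projections $\Pi_n$ extend holomorphically across $J$. Moreover, there are integers $N,d\geq1$ with the following properties.
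\begin{enumerate}
\item The function $\lambda$ is bounded on bounded sets and continues to $\{\zeta\in\C_+:|\zeta|>N\}$. For $|\xi+n|>N$,
\begin{equation}\label{asym}
|\lambda_n(\xi)-\xi-n|+\|\Pi_n(\xi)-P_n\|\leq C/|\xi+n| .
\end{equation}
\item For $\xi\in J$, there is a Riesz basis of eigenvectors of $L(0,\xi)$.
\item With $\Delta(\xi)=\prod_{b\in\cB/\Z}(e^{2\pi i\xi}-e^{2\pi ib})^d$, every eigenprojection $\Pi$ of $L(0,\xi)$, $\xi\in\overline{\C_+}\setminus\cB$, satisfies $\|\Delta(\xi)\Pi\|\leq C$.
\end{enumerate}
\end{prop}

\begin{proof}
By exponential decay, $R=R_{\gamma_0}(\xi)$ is holomorphic for $\im\xi>-\delta/2$. By \eqref{ibp}, both $R$ and $R(p+\xi)$ are bounded there. The identity
\[
\mu R(p+\xi-\mu)^{-1}=R(p+\xi)(p+\xi-\mu)^{-1}-R
\]
then gives
\[
\|R(p+\xi-\mu)^{-1}\|\leq\frac C{|\mu|}\Bigl(1+\frac1{\operatorname{dist}(\mu,\xi+\Z)}\Bigr).
\]
A Neumann series shows that, if $N$ is large and $|\xi+n|>N$, the disc of radius $\frac14$ about $\xi+n$ contains exactly one eigenvalue, which is simple and obeys \eqref{asym}. Every eigenvalue of modulus greater than $N+1$ is of this kind. Since eigenvalues satisfy $\im\mu\geq\im\xi-\|R\|$, all of them are of this kind when $\im\xi$ is large.

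Locally in $\xi$, the remaining eigenvalues are among those of a finite holomorphic matrix. The set of $\xi$ with a multiple eigenvalue is therefore locally the zero set of a discriminant. It contains no point with large imaginary part, so it is discrete in $\{\im\xi>-\delta/2\}$. Hence $\cB/\Z$ is finite. Lagrange interpolation bounds the eigenprojections of the finite matrix by a negative power of its discriminant, which gives (3).

The eigenvalues form a covering of $\C_+\setminus\cB$, and $D$ is simply connected. We label the branches over $D$ by their behavior for large $\im\xi$. Covariance gives $\lambda_n(\xi)=\lambda_0(\xi+n)$, and we set $\lambda=\lambda_0$. Moving vertically upward from $\xi$, we see that for $|\xi+n|>N$ the branch $\lambda_n$ is the eigenvalue near $\xi+n$. The other branches are then bounded by $N+1$. This proves (1), and (2) follows from \eqref{asym} and (F1).
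\end{proof}

The function $\lambda$ gives a precise meaning to the inverse of the series \eqref{gen}. By Lemma \ref{lem:lax} it is conserved, as is the \emph{spectral curve}
\[
\Sigma=\bigl\{(\xi,\mu):\ \xi\in(\C_+\setminus\cB)/\Z,\ \ \mu\text{ is an eigenvalue of }L(0,\xi)\bigr\}.
\]
This is a Riemann surface with local coordinate $\xi$. We denote by $\partial\Sigma$ the set of pairs $(\xi,\mu)$ of the same kind with $\xi\in(\R\setminus\cB)/\Z$. For a homogeneous state $f(p)$, the operator $L$ is diagonal and $\lambda$ equals
\begin{equation}\label{lamf}
\lambda_f(\zeta)=\zeta+\frac\kappa{2\pi}\int_\R\frac{f(\eta)}{\zeta-\eta}\,d\eta .
\end{equation}

\section{Statement of the main results}\label{sec:main}

For $\omega\in\R^g$, let $\T_\omega$ be the closure of $\{\omega t:t\in\R\}$ in $\T^g$. It is a torus, possibly reduced to a point.

\begin{thm}\label{main}
Let $\kappa=\pm1$ and $\gamma_0\in\cD$. There are $g<\infty$, $\omega\in\R^g$ and continuous maps $\Phi_\pm:\T_\omega\to\cX$ such that $\gamma^\pm(t)=\Phi_\pm(\omega t)$ solve \eqref{alber} in the sense of distributions, and for every $r>0$
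\[
\lim_{t\to\pm\infty}\ \sup_{|x-y|\leq r}|\gamma(t,x,y)-\gamma^\pm(t,x,y)|=0 .
\]
\end{thm}

\begin{rmk}
By equidistribution, the averages of $\gamma(t)^{\otimes k}$ over $[0,T]$ converge to $\int\Phi_+(\theta)^{\otimes k}\,d\theta$, where $d\theta$ is the Haar probability measure on $\T_\omega$. This is a stationary solution of the GP hierarchy, written as an average of de Finetti type over a finite-dimensional torus.
\end{rmk}

Our second result is a criterion for Landau damping of large solutions.

\begin{thm}\label{thm:damp}
For $\gamma_0\in\cD$, the following are equivalent:
\begin{enumerate}
\item $\|\rho(t)-\bar\rho\|_\infty\to0$ as $t\to+\infty$;
\item some limit point of $\gamma(t)$ in $\cX$ as $t\to+\infty$ depends only on $x-y$;
\item $\lambda$ extends holomorphically to $\C_+$.
\end{enumerate}
In that case $\gamma(t)\to f_\infty(p)$ in $\cX$, both as $t\to+\infty$ and as $t\to-\infty$, where $f_\infty(\xi)=-2\kappa\im\lambda(\xi+i0)$.
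\end{thm}

For a homogeneous state and an integer $k\geq1$, put $\cE_k(\zeta)=\lambda_f(\zeta+k)-\lambda_f(\zeta)$. The equation $\cE_k(\zeta)=0$ is Alber's dispersion relation, and a root in $\C_+$ gives a linear mode growing like $e^{2kt\im\zeta}$. We then call $k$ \emph{unstable}. We call $f$ \emph{nondegenerate} if the $\cE_k$ have no real zeros, their zeros in $\C_+$ are simple, and no two of them have a zero in common.

\begin{thm}\label{thm:rec}
Let $f(p)\in\cD$ be nondegenerate, with at least one unstable $k$. Let $m\in C^\infty(\T)$ be real, with $\hat m(k)\neq0$ for every unstable $k$. Let $\gamma_\eps(t)$ be the solution with data $(1+\eps m)f(p)(1+\eps m)$, $\eps>0$, and let $\gamma_\eps^+(t)$ be its final state. Then the densities satisfy
\begin{equation}\label{shadow}
\lim_{\eps\to0}\ \sup_{t\in\R}\|\rho_\eps(t)-\rho_\eps^+(t)\|_\infty=0 .
\end{equation}
Moreover, there is $c>0$ such that, as $\eps\to0$,
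\begin{equation}\label{recur}
\liminf_{t\to+\infty}\|\rho_\eps(t)-\bar\rho_\eps\|_\infty=o(1),\qquad\limsup_{t\to+\infty}\|\rho_\eps(t)-\bar\rho_\eps\|_\infty\geq c .
\end{equation}
\end{thm}

Thus the modulation grows to size one and almost disappears again, infinitely often.

\begin{rmk}
The hypothesis is easy to check. Let $\kappa=-1$ and let $f$ be even and strictly decreasing on $(0,\infty)$, for instance a Gaussian. On $\R$, the function $\im\cE_k=\frac12(f(\xi+k)-f(\xi))$ vanishes only at $-k/2$, where $\cE_k=2\re\lambda_f(k/2)$. Suppose that none of these numbers is zero. By the argument principle, $\cE_k$ has one zero in $\C_+$ if $\re\lambda_f(k/2)<0$, and none otherwise. By symmetry this zero has real part $-k/2$. Hence $f$ is nondegenerate. Every large multiple of $f$ has an unstable $k$.
\end{rmk}

\section{Bloch eigenfunctions for large times}\label{sec:bloch}

In this section we normalize the eigenfunctions of $L(t,\xi)$ so that they stay bounded for all time, identify the frequencies $\omega$, and study the limits as $t\to+\infty$.

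\subsection{A bound which is uniform in time}

Fix $C_1$ such that $\im\mu+C_1\geq1$ on $\Sigma$. The maximum principle holds in the following form: a subharmonic function on $\Sigma$ which is bounded above, and has upper limit at most $0$ at every point of $\partial\Sigma$, is non-positive. Indeed, the function $\log|\Delta(\xi)/(\mu+iC_1)|$ is harmonic, bounded above, and tends to $-\infty$ outside compact subsets of $\Sigma\cup\partial\Sigma$. It suffices to add a small positive multiple of it.

By Proposition \ref{prop:curve}(1), $\im\mu^2$ is bounded on $\partial\Sigma$. Near each point of $\partial\Sigma$ the surface is a half-disc. Perron's method therefore gives a bounded harmonic function $a$ on $\Sigma$ which takes the values $\im\mu^2$ continuously on $\partial\Sigma$. It is unique by the maximum principle. Choose $A$ holomorphic on $D$ with $\im A(\zeta)=a(\zeta,\lambda(\zeta))$, and set
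\[
A_n(\xi)=A(\xi+n),\qquad\Omega_n=\lambda_n^2-A_n .
\]
By Schwarz reflection, $\Omega_n$ extends across $J$ and is real there. For $\xi\in D\cup J$ we define the rank one operators
\[
F_n^t(\xi)=e^{-itA_n}S(t,\xi)\Pi_n,\qquad G_n^t(\xi)=e^{itA_n}\Pi_nS(t,\xi)^{-1}.
\]
They satisfy
\begin{equation}\label{alg}
L(t,\xi)F_n^t=\lambda_nF_n^t,\qquad G_n^tL(t,\xi)=\lambda_nG_n^t,\qquad G_n^tF_l^t=\delta_{nl}\Pi_n .
\end{equation}
By \eqref{SU} and the completeness of the eigenvectors,
\begin{equation}\label{bdry}
F_n^t=e^{it\Omega_n}U(t,\xi)\Pi_n,\qquad G_n^t=e^{-it\Omega_n}\Pi_nU(t,\xi)^*\qquad\text{on }J .
\end{equation}

\begin{prop}\label{prop:bound}
There is $C$ such that $\|F_n^t(\xi)\|+\|G_n^t(\xi)\|\leq C/|\Delta(\xi)|$ for all $t\in\R$, $n\in\Z$ and $\xi\in D$. The same bound holds for all analytic continuations within $\C_+\setminus\cB$.
\end{prop}

\begin{proof}
Let $\Pi$ be the eigenprojection at $(\xi,\mu)\in\Sigma$. By covariance,
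\[
\log\|\Delta(\xi)S(t,\xi)\Pi\|+t\,a(\xi,\mu)
\]
is a well-defined subharmonic function on $\Sigma$. For fixed $t$ it is bounded above, by Lemma \ref{lem:lax} and Proposition \ref{prop:curve}(3). On $\partial\Sigma$ it equals $\log\|\Delta\Pi\|$, by \eqref{SU} and unitarity. The maximum principle bounds it independently of $t$, which is the claim for $F_n^t$. For $G_n^t$ we use $\log\|\Delta\Pi S^{-1}\|-ta$.
\end{proof}

\subsection{The frequencies}\label{sec:freq}

By covariance it is enough to consider slits and points of $\cB$ with real part in $[0,1)$.

The points of $\cB$ divide these slits into finitely many open segments. Across a segment, $\lambda_n$ continues to $\lambda_{\pi(n)}$ for a permutation $\pi$. Since $a$ is a function on $\Sigma$, the continuation of $A_n$ is $A_{\pi(n)}+c$ with a real constant $c$. For large $|n|$ we have $\pi(n)=n$ and $c=0$, because $a(\zeta,\lambda(\zeta))$ has only removable singularities in the simply connected set $\{\zeta\in\C_+:|\zeta|>N\}$. So these constants form a finite set $\cC$.

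Next let $b\in\cB\cap\C_+$, and let $\mu$ be a multiple eigenvalue of $L(0,b)$. We call $(b,\mu)$ a \emph{singular pair}; there are finitely many. Let $O$ be a small disc about $b$. Its left half lies in $D$. The eigenvalues which tend to $\mu$ as $\xi\to b$ have a total projection $P(\xi)$ of finite rank, holomorphic on $O$. We write $\sum'$ for sums over these eigenvalues. They fall into Puiseux cycles, each of which is a punctured disc in $\Sigma$. There $a$ is bounded, so $a=\im\tilde A$ with $\tilde A$ holomorphic on the full disc. On the left half of $O$, the differences $A_n-\tilde A(\xi,\lambda_n)$ are real constants, and we add them to $\cC$. The operator
\[
\bA(\xi)={\sum}'\tilde A(\xi,\lambda_n)\Pi_n(\xi)
\]
is single-valued on $O\setminus\{b\}$. By Proposition \ref{prop:curve}(3), $e^{it\bA}$ has a pole of order at most $d$ at $b$, for every $t$.

Let $\cO$ be the space of holomorphic $w:O\to\frh$ with $Pw=w$. Put $\cM_t=e^{it\bA}\cO$, let $\cL$ be the linear span of all the $\cM_t$, and let $\cL_0=(\xi-b)^d\cL$. The spaces $\cL$ and $\cL_0$ are invariant under $e^{it\bA}$, and
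\[
(\xi-b)^d\cO\subset\cL_0\subset\cM_t\subset\cL\subset(\xi-b)^{-d}\cO .
\]
Hence $\cL/\cL_0$ has finite dimension, and the class of $w\in\cL$ is a linear function of finitely many of its Laurent coefficients. On this quotient $e^{it\bA}$ induces a continuous group $e^{itT}$, and
\[
\Lambda_t:=\cM_t/\cL_0=e^{itT}\Lambda_0 .
\]

\begin{defn}\label{def:omega}
The entries of $\omega$ are the elements of $\cC$, together with the real parts of the eigenvalues of the maps $T$ for all singular pairs.
\end{defn}

\subsection{Separation by velocities}\label{sec:sep}

We call $(t_j)\subset\R$ a \emph{limiting sequence} if the following converge as $j\to\infty$: the states $\gamma(t_j)$ in $\cX$; the subspaces $\Lambda_{t_j}$, for each singular pair; and $F_n^{t_j}$ and $G_n^{t_j}$, for each $n$, locally uniformly on $D$ in the Hilbert--Schmidt norm. We denote the limits by $\gamma_\infty,\Lambda,F_n,G_n$, and use primes for a second sequence $(t_j')$.

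Every sequence has a limiting subsequence. Indeed, for $\xi\in D$, \eqref{alg} and the bound on $R_{\gamma(t)}(\xi)$ show that $F_n^t$ and $(G_n^t)^*$ are bounded from $\frh$ to $H^1$, uniformly in $t$. Since $F_n^t=F_n^t\Pi_n$ and $G_n^t=\Pi_nG_n^t$, both families are precompact, and Montel's theorem applies. By (F2), $F_n$ and $G_n$ have boundary values on $J$.

\begin{prop}\label{prop:sep}
Let $(t_j)$ and $(t_j')$ be limiting sequences tending to $+\infty$. Then for almost every $\xi\in\R$ and all finitely supported $(c_n)$ with $|c_n|\leq1$,
\[
\Bigl\|\sum_nc_nF_n'(\xi)G_n(\xi)\Bigr\|\leq1 .
\]
\end{prop}

\begin{proof}
Define the velocities $v_n=d\Omega_n/d\xi$ on $J$. For $n\neq l$, \eqref{asym} and the boundedness of $a$ give
\[
\im(\Omega_n-\Omega_l)=2(n-l)\im\xi+O(1)\qquad\text{as }\im\xi\to\infty .
\]
So $\Omega_n-\Omega_l$ is not constant on the connected set $D$. It follows that the $v_n(\xi)$ are pairwise distinct for all but countably many $\xi\in J$.

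After passing to a subsequence, $e^{it_j\Omega_n}U(t_j,\cdot)$ converges for each $n$ to some $X_n$, in the weak-$*$ topology of bounded operator-valued functions on $\R$. By \eqref{bdry} and (F2),
\[
F_n=X_n\Pi_n,\qquad G_n=\Pi_nX_n^*\qquad\text{almost everywhere.}
\]

Suppose that $v_l(\xi_0)<v_n(\xi_0)$. Then $\im(\Omega_n-\Omega_l)>0$ on a small upper half-disc centered at $\xi_0$. By Proposition \ref{prop:bound}, the functions $e^{it_j(\Omega_n-\Omega_l)}F_l^{t_j}$ are uniformly bounded there and tend to zero. Their boundary values are $e^{it_j\Omega_n}U(t_j,\cdot)\Pi_l$, so $X_n\Pi_l=0$ near $\xi_0$. If $v_l(\xi_0)>v_n(\xi_0)$, we argue in the same way with $e^{it_j(\Omega_l-\Omega_n)}G_l^{t_j}$. Thus, almost everywhere,
\begin{equation}\label{sort}
X_n\Pi_l=0\ \text{ if }v_l<v_n,\qquad\Pi_lX_n^*=0\ \text{ if }v_l>v_n .
\end{equation}

Let $E_n(\xi)$ be the closed span of the eigenvectors of $L(0,\xi)$ with $v_l\leq v_n$, and $E_n^-(\xi)$ that of the eigenvectors with $v_l<v_n$. Let $Q_n(\xi)$ be the orthogonal projection on the line $E_n\ominus E_n^-$. These projections are measurable in $\xi$, mutually orthogonal, and independent of the sequence of times. As $(1-\Pi_n)E_n\subset E_n^-$, we have $Q_n\Pi_nQ_n=Q_n$.

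By the Riesz basis property, $E_n$ is the common kernel of the $\Pi_l$ with $v_l>v_n$. So \eqref{sort} says that the range of $X_n^*$ lies in $E_n$ and is orthogonal to $E_n^-$. In other words $X_n=X_nQ_n$, and likewise $X_n'=X_n'Q_n$. Therefore $F_n'G_n=X_n'Q_nX_n^*$ and, with all sums over the support of $(c_n)$,
\[
\sum c_nF_n'G_n=\Bigl(\sum c_nX_n'Q_n\Bigr)\Bigl(\sum X_nQ_n\Bigr)^* .
\]
The first factor is the weak-$*$ limit of the contractions $U(t_j',\cdot)\sum c_ne^{it_j'\Omega_n}Q_n$, so it is a contraction. The same holds for the second. A countable dense set of sequences $(c_n)$ gives a common null set.
\end{proof}

\section{Final states for general solutions}\label{sec:final}

We now turn the boundary estimate of Proposition \ref{prop:sep} into a conjugacy. Call two limiting sequences \emph{matched} if $e^{ic(t_j-t_j')}\to1$ for all $c\in\cC$, and $\Lambda=\Lambda'$ for every singular pair. In the next proposition they need not tend to infinity.

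\begin{prop}\label{prop:conj}
Let $(t_j)$ and $(t_j')$ be matched. Suppose that, almost everywhere on $\R$,
\begin{equation}\label{K}
\Bigl\|\sum c_nF_n'G_n\Bigr\|\leq K,\qquad\Bigl\|\sum c_nF_nG_n'\Bigr\|\leq K
\end{equation}
for all finitely supported $(c_n)$ with $|c_n|\leq1$. Then there is a $K$-conjugacy between $\gamma_\infty$ and $\gamma_\infty'$.
\end{prop}

\begin{proof}
For $s>0$ let $\chi_s(\mu)=(1-is(\mu+iC_1))^{-2}$, so that $|\chi_s|\leq1$ on $\Sigma$. Define on $D$ the covariant family
\[
Z_s=\sum_n\chi_s(\lambda_n)F_n'G_n,\qquad F_n'G_n=\lim_{j\to\infty}e^{i(t_j-t_j')A_n}S(t_j')\Pi_nS(t_j)^{-1}.
\]
By \eqref{asym} and Proposition \ref{prop:bound}, the series converges absolutely and $\|Z_s\|\leq C_s|\Delta|^{-2}$.

\emph{Step 1: $Z_s$ extends holomorphically to $\C_+$.} The limit above does not change when an element of $\cC$ is added to $A_n$. By Vitali's theorem, $F_n'G_n$ therefore continues across each open segment of a slit to $F_{\pi(n)}'G_{\pi(n)}$. So $Z_s$ is holomorphic on $\C_+\setminus\cB$.

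Let $b\in\cB\cap\C_+$. If $\lambda_n$ tends to a simple eigenvalue at $b$, the functions under the limit continue holomorphically from the left half of $O$ to $O$. By the maximum modulus principle they are bounded near $b$, uniformly in $n$ and $j$. Hence the sum of these terms is regular at $b$.

It remains to treat the finite sum $\sum'$ belonging to a singular pair. Fix $\phi\in\frh$ and set
\[
w_j=e^{it_j\bA}\chi_s(L(0,\xi))P\,S(t_j)^{-1}\phi\in\cM_{t_j},\qquad Y_j=S(t_j')e^{-it_j'\bA}P .
\]
By Proposition \ref{prop:bound}, $w_j$ and $Y_j$ are bounded on compact subsets of $O\setminus\{b\}$, uniformly in $j$. On the left half of $O$, $Y_jw_j$ converges to $\sum'\chi_s(\lambda_n)F_n'G_n\phi$. The classes of the $w_j$ in $\cL/\cL_0$ are bounded and lie in $\Lambda_{t_j}$. Since $\Lambda=\Lambda'$, there are $w_j'\in\cM_{t_j'}$ such that $w_j'-w_j$ tends to zero in a fixed finite-dimensional complement of $\cL_0$ in $\cL$. The functions $Y_jw_j'$ are holomorphic on all of $O$, by the definition of $\cM_{t_j'}$. They are uniformly bounded on each circle about $b$, and have the same limit as $Y_jw_j$ on the left half of $O$. So this limit is regular at $b$.

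\emph{Step 2: $\|Z_s\|\leq K$ on $\C_+$.} Let $\Delta_0$ be the product of the factors of $\Delta$ for which $b$ is real. It is outer, because $1-e^{2\pi i(\xi-b)}$ has positive real part. By Step 1 and covariance, $\Delta_0^2Z_s$ is bounded on $\C_+$. The boundary values of $Z_s$ have norm at most $K$ by \eqref{K}. We conclude by applying (F3) to the matrix elements of $Z_s$.

\emph{Step 3: the limit $s\to0$.} Let $\xi\in H\subset D$. The identities \eqref{alg} pass to the limit. So $F_n\neq0$, and its range is the eigenspace of $L_{\gamma_\infty}(\xi)$ for $\lambda_n(\xi)$. These lines span a dense subspace by Lemma \ref{lem:rigid}(1), and $Z_sF_n=\chi_s(\lambda_n)F_n'$. Hence $Z_s$ converges strongly on $H$ to a covariant holomorphic family $Z$ with $\|Z\|\leq K$ and $ZF_n=F_n'$. Exchanging the two sequences produces its inverse, with the same bound. Since $Z$ maps eigenvectors to eigenvectors with the same eigenvalue, it intertwines the two resolvents.
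\end{proof}

\subsection{The proof of Theorem \ref{main}}

\begin{proof}
Let $\omega$ be as in Definition \ref{def:omega}. Let $\mathcal G\subset\T_\omega\times\cX$ be the compact set of limit points of $(\omega t,\gamma(t))$ as $t\to+\infty$. Its projection on $\T_\omega$ is onto. We claim that it is a graph.

Suppose that $(\theta,\gamma_\infty)$ and $(\theta,\gamma_\infty')$ are reached along $t_j,t_j'\to+\infty$. We may assume that both sequences are limiting. As $\omega(t_j-t_j')\to0$ in $\T^g$, they are matched, by Lemma \ref{lem:grass}. Proposition \ref{prop:sep} gives \eqref{K} with $K=1$. Proposition \ref{prop:conj} and Lemma \ref{lem:rigid}(2) now give $\gamma_\infty=\gamma_\infty'$.

Thus $\mathcal G$ is the graph of a map $\Phi_+$, which is continuous because $\mathcal G$ is compact. By compactness again, the distance in $\cX$ from $\gamma(t)$ to $\Phi_+(\omega t)$ tends to zero. For periodic kernels this is the asserted convergence on strips.

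Finally, choose $\tau_j\to+\infty$ with $\omega\tau_j\to0$. Then
\begin{equation}\label{shift}
\gamma^+(t)=\lim_{j\to\infty}\gamma(t+\tau_j)\qquad\text{for every }t\in\R ,
\end{equation}
and $\gamma^+$ solves \eqref{alber} by dominated convergence. For $t\to-\infty$ the argument is the same, with the order of the velocities reversed.
\end{proof}

\subsection{Further applications}

\begin{proof}[Proof of Theorem \ref{thm:damp}]
By \eqref{transport}, (1) implies (2).

Assume (2). By Bochner's theorem the limit point is the Fourier transform of a finite positive measure $f$, and the eigenvalues of its Lax operator are given by \eqref{lamf}. For $\zeta\in H$, the eigenvalue of $L_\gamma(\zeta)$ near $\zeta$ is conserved, and it is continuous in $\gamma\in\cX$. Hence $\lambda=\lambda_f$ on $H$, which proves (3). Since $\lambda(\zeta)-\zeta$ is bounded, the measure $f$ is absolutely continuous, with density $-2\kappa\im\lambda(\xi+i0)$.

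Assume (3). Then $\zeta\mapsto(\zeta,\lambda(\zeta))$ identifies $\C_+\setminus\cB$ with $\Sigma$, and $a=\im(\lambda^2-\zeta^2)$. We may take $A=\lambda^2-\zeta^2$ and $\tilde A(\xi,\lambda_n)=A_n$, so that $\cC\subset\{0\}$. At a singular pair $(b,\mu)$, the entries of $e^{itT}$ are combinations of Laurent coefficients of functions $e^{itA_n}\Pi_nw$, hence of polynomials in $t$ times $e^{itA_n(b)}$. So the eigenvalues of $T$ are among the numbers $A_n(b)=\mu^2-(b+n)^2$. These have distinct imaginary parts, and $\Lambda_t$ converges by Lemma \ref{lem:grass}. Consequently any two limiting sequences tending to $+\infty$ are matched. As in the proof of Theorem \ref{main}, $\gamma(t)$ converges to some $\gamma_\infty$.

The Galilean transform $e^{i(x-y)}\gamma(t,x-2t,y-2t)$ is also a solution with data in $\cD$. Its Lax operator at time zero is $L(0,\xi-1)+1$, so it satisfies (3) and converges too. Hence $\gamma_\infty(x-2t,y-2t)$ has a limit as $t\to+\infty$. Being periodic in $t$, it is constant. So $\gamma_\infty$ depends only on $x-y$, which gives (1), and $\gamma_\infty=f_\infty(p)$ by the computation made under (2). The same argument applies as $t\to-\infty$.
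\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
The constant $C_0$ and the constants in \eqref{asym} can be taken independent of $\eps\in(0,1]$. Write $\lambda_f=\zeta-i\kappa r(\zeta)$. By \eqref{lamf}, $\re r>0$ on $\C_+$, and
\[
L_\eps(0,\xi)=p+\xi-i\kappa(1+\eps m)\,r(p+\xi)\,(1+\eps m).
\]

\emph{Step 1: the double points open.} For $\eps=0$ and $\im\xi\geq0$, the only multiple eigenvalues are double ones, $\lambda_f(b+n)=\lambda_f(b+l)$, with $b\in\C_+$ and $n-l\geq1$ unstable. Away from these, all eigenvalues remain simple for small $\eps$, by \eqref{asym} and compactness. Near such a point, $L_\eps(0,\xi)$ acts on a two-dimensional spectral subspace by a holomorphic matrix
\[
\operatorname{diag}\bigl(\lambda_f(\xi+n),\lambda_f(\xi+l)\bigr)+\eps W(\xi)+O(\eps^2),
\]
where
\[
W_{12}(b)W_{21}(b)=-|\hat m(n-l)|^2\bigl(r(b+n)+r(b+l)\bigr)^2\neq0 .
\]
At $\xi=b+\eps z$ with $z$ bounded, its discriminant is
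\[
\eps^2\Bigl[\bigl(\cE_{n-l}'(b+l)z+W_{11}(b)-W_{22}(b)\bigr)^2+4W_{12}(b)W_{21}(b)\Bigr]+O(\eps^3).
\]
By Rouch\'e's theorem, the double zero at $b$ splits into two simple zeros.

Near such a simple zero $b_\eps$, the two eigenvalues $\lambda_\pm$ form one cycle, and $|\lambda_+-\lambda_-|$ is comparable to $|\xi-b_\eps|^{1/2}$. The corresponding values of $\tilde A$ differ by $O(|\xi-b_\eps|^{1/2})$. Hence
\[
\bA=\tilde A_-P+\frac{\tilde A_+-\tilde A_-}{\lambda_+-\lambda_-}\bigl(L_\eps(0,\xi)-\lambda_-\bigr)P
\]
is bounded, and so holomorphic. Thus $\Lambda_t$ is constant at every singular pair.

\emph{Step 2: proof of \eqref{shadow}.} For real $\xi$ and $\eps=0$, all eigenvalues are simple. By \eqref{asym} and dominated convergence, after relabeling, $\sum_n\|\Pi_n-P_n\|^2\to0$ as $\eps\to0$, uniformly in real $\xi$. So the map $e_n\mapsto\Pi_ne_n$ tends to the identity in norm, and
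\[
K_\eps:=\sup_{\xi\in J}\ \sup_{|c_n|\leq1}\Bigl\|\sum c_n\Pi_n(\xi)\Bigr\|\longrightarrow1 .
\]

Fix $\eps$ and $t$. Take $t_j=t$ and $t_j'=t+\tau_j$, with $\tau_j$ as in \eqref{shift}. By Step 1, after extraction these sequences are matched. On $\R$, the operator $\sum c_nF_n'G_n$ is the weak-$*$ limit of
\[
U(t_j',\cdot)\Bigl(\sum c_ne^{i\tau_j\Omega_n}\Pi_n\Bigr)U(t,\cdot)^*,
\]
and similarly for $\sum c_nF_nG_n'$. So \eqref{K} holds with $K_\eps$, and there is a $K_\eps$-conjugacy between $\gamma_\eps(t)$ and $\gamma_\eps^+(t)$.

Now let $\eps\to0$ along a sequence, with arbitrary times $t_\eps$, such that $\gamma_\eps(t_\eps)\to\gamma_1$ and $\gamma_\eps^+(t_\eps)\to\gamma_2$ in $\cX$. After extraction, the conjugacies $Z_\eps$ and their inverses converge in the weak operator topology to holomorphic families on $H$. Let $r_{1,\eps}$ and $r_{2,\eps}$ be the resolvents of the two Lax operators at the point $\xi+\frac12$. They converge in norm to compact operators with dense range, and $Z_\eps r_{1,\eps}=r_{2,\eps}Z_\eps$. It follows that $Z_\eps^{\pm1}$ converge strongly. The limit is a $1$-conjugacy, so $\gamma_1=\gamma_2$. By compactness of $\cX$, this proves \eqref{shadow}.

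\emph{Step 3: the modulation reaches size one.} Suppose that $\sup_t\|\rho_\eps(t)-\bar\rho_\eps\|_\infty\to0$ along a sequence $\eps\to0$. By \eqref{transport}, any limit of states $\gamma_\eps(t_\eps)$ depends only on $x-y$. Its eigenvalue near $\zeta\in H$ is $\lambda_f(\zeta)$, so it equals $f(p)$. Hence $\gamma_\eps(t)\to f(p)$ in $\cX$, uniformly in $t$.

Take a simple zero $b_\eps\to b$ from Step 1, with double eigenvalue $\mu_\eps$ and indices $n>l$. Let $P(t)$ be the corresponding Riesz projection of $L_\eps(t,b_\eps)$, and put
\[
\Theta(t)=(L_\eps(t,b_\eps)-\mu_\eps)P(t).
\]
Uniformly in $t$, the operator $\Theta$ is bounded and $P(t)=P_n+P_l+o(1)$. We have $\Theta^2=0$. Also $\Theta\neq0$, since otherwise the discriminant would have a double zero. Let $\beta=\langle e_n,\Theta e_l\rangle$ and $\beta'=\langle e_l,\Theta e_n\rangle$. Up to $o(\|\Theta\|)$, the operator $\Theta$ equals its $2\times2$ block on $e_n,e_l$. As $\Theta^2=0$, the squares of the diagonal entries of this block are $-\beta\beta'+o(\|\Theta\|^2)$. Hence $\|\Theta\|\leq C(|\beta|+|\beta'|)$.

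By \eqref{lax}, $i\partial_t\Theta=[h,\Theta]$, and the potential in $h$ is within $o(1)$ of a constant. With $\nu=2(n-l)\im b_\eps$, which stays bounded away from z<br>ero, we obtain for small $\eps$
\[
\frac d{dt}\bigl(|\beta|^2-|\beta'|^2\bigr)=2\nu\bigl(|\beta|^2+|\beta'|^2\bigr)+o(\|\Theta\|^2)\geq\nu\bigl(|\beta|^2+|\beta'|^2\bigr)>0 .
\]
So $|\beta|^2-|\beta'|^2$ is nonzero at some time, and it grows exponentially either forward or backward from that time. This contradicts the boundedness of $\Theta$. Therefore $\sup_t\|\rho_\eps(t)-\bar\rho_\eps\|_\infty\geq2c$ for some $c>0$ and all small $\eps$.

\emph{Step 4: conclusion.} By \eqref{shadow} and Step 3, $\|\rho_\eps^+(t)-\bar\rho_\eps\|_\infty$ is at least $c$ at some time, and it is $o(1)$ at $t=0$. By \eqref{shift}, each value of this function is a limit point of $\|\rho_\eps(t)-\bar\rho_\eps\|_\infty$ as $t\to+\infty$. This proves \eqref{recur}.
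\end{proof}

\end{document}
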